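\documentclass[a4paper]{amsart}

\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prp}[lma]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}

\theoremstyle{definition}
\newtheorem{pgr}[lma]{}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{qst}[lma]{Question}
\newtheorem{pbm}[lma]{Problem}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\NNbar}{\overline{\mathbb{N}}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\ca}{$C^*$-al\-ge\-bra}
\newcommand{\CuSgp}{$\mathrm{Cu}$-sem\-i\-group}
\newcommand{\CuMor}{$\mathrm{Cu}$-morphism}
\newcommand{\dn}{{\downarrow}}
\newcommand{\andSep}{\quad\text{and}\quad}
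\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[The range of the Cuntz semigroup]{The range of the Cuntz semigroup on simple $C^*$-algebras of stable rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which abstract Cuntz semigroups come from separable, simple \ca{s} of stable rank one.
Apart from $\NNbar$, they are exactly the semigroups of intervals associated to a countable, atomless, simple Riesz group and an arbitrary subgroup.
No comparison property is assumed.

As applications, we show that every simple, nonelementary \ca{} of stable rank one has an almost divisible Cuntz semigroup and, if unital, contains a unital copy of the Jiang-Su algebra.
\end{abstract}

\maketitle

\section{Introduction}

The Cuntz semigroup $\Cu(A)$, which goes back to \cite{Cun78}, records how the positive elements in the stabilization of a \ca{} $A$ compare to each other.
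It distinguishes simple, nuclear \ca{s} with the same $K$-theory and traces \cite{Tom08}, and it is the main invariant available beyond the classifiable case.

Coward, Elliott and Ivanescu \cite{CEI08} placed this invariant in a category of ordered monoids, whose objects are called \CuSgp{s}.
Antoine, Perera and Thiel equipped the category with tensor products and bivariant objects \cite{APT18,APT20a}, and developed the resulting calculus of products, semirings and semimodules in \cite{APT20b}.
These constructions take place among abstract objects, and one would like to know which of those objects come from \ca{s}.
This is the \emph{range problem};
see \cite{GP22} and \cite{Vil22}.

Answers are known for AF-algebras (\cite{EHS80}, \cite[Corollary~5.5.13]{APT18}) and for AI-algebras \cite{Vil22}.
For simple, $\mathcal{Z}$-stable \ca{s}, the Cuntz semigroup was computed in terms of projections and quasitraces in \cite{BPT08,ERS11}.
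In all these cases the semigroup is almost unperforated, so the phenomena that make it finer than $K$-theory and traces are absent.

These phenomena do occur in stable rank one.
In that class the Cuntz semigroup is known to have weak cancellation \cite{RW10} and Riesz interpolation \cite{APRT22}, and in the simple, nonelementary case all ranks are realized \cite{Thi20,APRT22}.
We solve the range problem for the simple algebras in this class.
Following Thiel and Vilalta \cite{TV22}, an element $x$ of a simple \CuSgp{} has \emph{thin boundary} if $x\ll x+t$ for every $t\neq 0$.
Given a subgroup $H$ of an ordered group $G$, we write $\Lambda(G,H)$ for the monoid of intervals in $G$ whose largest element, if it exists, belongs to $H$.

\begin{thm*}
For a \CuSgp{} $S$, the following are equivalent:
\begin{enumerate}
\item
$S\cong\Cu(A)$ for a separable, simple \ca{} $A$ of stable rank one.
\item
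$S$ is countably based, simple and weakly cancellative, it satisfies \textup{(O5)} and \textup{(O6)}, and its elements with thin boundary are sup-dense.
\item
$S\cong\NNbar$, or $S\cong\Lambda(G,H)$ for a countable, atomless, simple Riesz group $G$ and a subgroup $H\subseteq G$.
\end{enumerate}
\end{thm*}

The implications (1)$\Rightarrow$(2)$\Rightarrow$(3)$\Rightarrow$(1) are Corollary~\ref{cor:thin}, Theorem~\ref{thm:structure} and Theorem~\ref{thm:realization}.
Thus, the description of $\Cu(A)$ known in the $\mathcal{Z}$-stable case remains valid in stable rank one once the affine functions on the quasitraces are replaced by a Riesz group, which may be perforated, and there is no further restriction.

The implication (1)$\Rightarrow$(3) has consequences that were not available from Riesz interpolation and the realization of ranks;
see Corollaries~\ref{cor:divisible} and~\ref{cor:Z}.

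\begin{cor*}
Let $A$ be a simple, nonelementary \ca{} of stable rank one.
Then $\Cu(A)$ is almost divisible.
If $A$ is unital, then $\mathcal{Z}$ embeds unitally into $A$.
\end{cor*}

Both conclusions fail for general simple \ca{s};
see \cite{DHTW09} and \cite{RR13}.
The second was known in real rank zero \cite{ER06}.

The implication (3)$\Rightarrow$(1) also determines the range of the ordered $K_0$-group in our class; see Corollary~\ref{cor:K0}.
Particular perforated groups were realized by nuclear algebras in \cite{EV00,Tom05}.
We make no claim of nuclearity.
The special case $H=G$ gives algebras of real rank zero, for which realization was asked in \cite{OPP05} and, for general refinement monoids, in \cite[Question~E]{ABCPV26}.

In Section~\ref{sec:thin}, we show that thin boundaries are abundant, by adapting Householder's reduction of a Hermitian matrix to tridiagonal form, and we extract the pair $(G,H)$.
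The converse occupies Sections~\ref{sec:farkas} to~\ref{sec:realization}.
We build an inductive limit in which more and more positive elements are assigned a size in $G$.
Sizes can be assigned consistently because of an integral Farkas lemma for simple Riesz groups;
see Theorem~\ref{thm:farkas}.
Inequalities between sizes are then implemented by freely adjoining partial isometries, and Theorem~\ref{thm:adjoin} controls the comparisons and the $K_0$-classes that this creates.
Section~\ref{sec:appl} contains the applications.

\section{Preliminaries}
\label{sec:prelims}

\begin{pgr}
\label{pgr:Cu}
We write $\NN=\{0,1,\ldots\}$ and $\NNbar=\NN\cup\{\infty\}$.
In a positively ordered monoid, $x\ll y$ means that every increasing sequence whose supremum dominates $y$ has a term dominating $x$.
A \emph{\CuSgp} is a positively ordered monoid in which increasing sequences have suprema, every element is the supremum of a $\ll$-increasing sequence, and addition is compatible with $\ll$ and with such suprema.
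The elements with $x\ll x$ are called \emph{compact}, and they form a submonoid $S_c$.
We consider the following axioms.
\begin{itemize}
\item[(O5)]
If $x+y\leq z$, $x'\ll x$ and $y'\ll y$, there is $c$ with $x'+c\leq z\leq x+c$ and $y'\ll c$.
\item[(O6)]
If $x'\ll x\leq y+z$, there are $v\leq x,y$ and $w\leq x,z$ with $x'\leq v+w$.
\end{itemize}
A \CuSgp{} $S$ is \emph{weakly cancellative} if $x+z\ll y+z$ implies $x\ll y$.
It is \emph{simple} if $S\neq\{0\}$ and $x\leq\infty y:=\sup_n ny$ for all $x$ and all $y\neq0$.
A subset is \emph{sup-dense} if, whenever $x'\ll x$, it contains an element $y$ with $x'\leq y\ll x$.
If there is a countable sup-dense subset, then $S$ is \emph{countably based}.

The Cuntz semigroup of a \ca{} $A$ satisfies (O5) and (O6), it is countably based if $A$ is separable, and it is simple if and only if $A$ is;
see \cite{APT18,Rob13}.
It is weakly cancellative if $A$ has stable rank one \cite[Theorem~4.3]{RW10}.

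We need the following form of Glimm halving; see \cite[Proposition~5.2.1]{Rob13} and \cite[Sections~5.1 and~5.4]{APT18}.
Let $S\ncong\NNbar$ be simple and weakly cancellative, with (O5) and (O6).
Then, given $k\in\NN$ and nonzero $x_1,\ldots,x_n\in S$, there is $t\neq0$ with $kt\leq x_j$ for all $j$.
\end{pgr}

\begin{pgr}
\label{pgr:groups}
Ordered groups are partially ordered and abelian, and $g>0$ means $g\in G^+\setminus\{0\}$.
A nonzero, directed ordered group $G$ is \emph{simple} if every $g>0$ is an order unit.
In such a group:
\begin{itemize}
\item[($*$)]
If $d_1,\ldots,d_m>0$ and $E\subseteq G$ is finite, then $g+\sum_i q_id_i>0$ for all $g\in E$ and all $q\in\NN^m$ with $\sum_i q_i$ large enough.
\end{itemize}
By a \emph{state} we mean a positive homomorphism $G\to\RR$ that is normalized at a fixed order unit.
The states form a nonempty compact set.
If $s(g)>0$ for every state $s$, then $ng>0$ for some $n\geq1$;
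see \cite[Theorem~4.12]{Goo86}.

A \emph{simple Riesz group} is a simple ordered group with Riesz interpolation (equivalently, Riesz decomposition).
Torsion and perforation are allowed.
It is \emph{atomless} if there is no minimal element $g>0$, which excludes only $(\ZZ,\NN)$.
In an atomless, simple Riesz group, given $k\in\NN$ and $g_1,\ldots,g_n>0$, there is $e>0$ with $ke<g_j$ for all $j$.
Hence \emph{strict interpolation} holds: for finite families with $g_i<h_j$ there is $z$ with $g_i<z<h_j$.
Conversely, a simple ordered group with strict interpolation is an atomless, simple Riesz group.
\end{pgr}

\begin{dfn}
An \emph{interval} in an ordered group $G$ is an upward directed, downward hereditary subset of $G$ that contains $0$.
For $g\in G^+$, set $\dn g:=\{h\in G:h\leq g\}$.
Given a subgroup $H\subseteq G$, we let $\Lambda(G,H)$ consist of the intervals $\dn h$ with $h\in H\cap G^+$ and of all intervals without a largest element.
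We add intervals elementwise and order them by inclusion.
\end{dfn}

In $\Lambda(G,H)$, the supremum of an increasing sequence is its union.
Monoids of intervals were used by Perera \cite{Per97} to describe the Cuntz semigroup in real rank zero and stable rank one.

\begin{pgr}
Elements \emph{over} a \ca{} $A$ are finite matrices with entries in $A$.
For self-adjoint $h,k$ we have
\begin{equation}
\label{eq:mono}
h\leq k\quad\Longrightarrow\quad h_+\precsim k_+,
\end{equation}
since $h_+^3=h_+hh_+\leq h_+k_+h_+$.
Given a projection $E$, we call $y=EyE$ \emph{positive definite on $E$} if $y\geq\delta E$ for some $\delta>0$.
Representations of unital algebras are unital, possibly on the zero space.
We often use that a matrix over a unital \ca{} is left invertible if it is injective in every representation.
We abbreviate `residually finite-dimensional' by RFD.
\end{pgr}

\section{Thin boundaries and the structure of the Cuntz semigroup}
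\label{sec:thin}

In this section we prove the implications (1)$\Rightarrow$(2)$\Rightarrow$(3).
The starting point is that, in stable rank one, the kernel of a generic self-adjoint matrix is no larger than one coordinate.

\begin{lma}
\label{lma:jacobi}
Let $B$ be a unital \ca{} of stable rank one, and let $n\geq1$.
Then the self-adjoint elements $k\in M_n(B)$ such that $k^2+e_{11}$ is invertible are dense among all self-adjoint elements.
\end{lma}
\begin{proof}
We use induction, the case $n=1$ being trivial.
Let
\[
h=\begin{pmatrix} b & v^*\\ v & h_1\end{pmatrix}
\]
be self-adjoint, with $v\in M_{n-1,1}(B)$.
After a small perturbation, the first entry of $v$ is invertible.
Then $|v|$ is invertible and $v|v|^{-1}$ is an isometry.
Since $B$ has cancellation of projections, there is a unitary $U\in M_{n-1}(B)$ with $Uv=(|v|,0,\ldots,0)^T$.
Conjugation by $1\oplus U$ fixes $e_{11}$, so we may assume that $v$ has this form.

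By induction, choose a self-adjoint $k_1$ close to $h_1$ that satisfies the conclusion in $M_{n-1}(B)$, and let $k$ be obtained from $h$ by replacing $h_1$ with $k_1$.
In any representation, let $\xi=(\xi_1,\ldots,\xi_n)$ be annihilated by $k^2+e_{11}$.
Then $\xi_1=0$ and $k\xi=0$.
The first row of $k$ gives $|v|\xi_2=0$, so $\xi_2=0$.
The other rows give $k_1(\xi_2,\ldots,\xi_n)=0$.
Hence $\xi=0$ by the choice of $k_1$.
\end{proof}

The next result does not require simplicity.

\begin{thm}
\label{thm:thin}
Let $A$ be a \ca{} of stable rank one, and let $x',x,d\in\Cu(A)$ satisfy $x'\ll x\leq\infty d$.
Then there are $y',y\in\Cu(A)$ such that
\[
x'\ll y'\ll y\ll x\andSep y\leq y'+d.
\]
\end{thm}
\begin{proof}
Let $B\subseteq A\otimes\KK$ be the hereditary subalgebra generated by a representative of $d$.
Its forced unitization $B^+$ has stable rank one.
Choose $x'\ll x_1\ll x_2\ll x_3\ll x$ and $n\geq1$ with $x_3\leq nd$.
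By R{\o}rdam's lemma, there is $a\in M_n(B)_+$ with $x_2\leq[a]\leq x_3$.
Choose $\varepsilon>0$ with $x_1\leq[(a-4\varepsilon)_+]$.

Applying Lemma~\ref{lma:jacobi} to $a-2\varepsilon$, we obtain a self-adjoint $k\in M_n(B^+)$ and $\delta\in(0,\varepsilon)$ such that
\[
a-3\varepsilon\leq k\leq a-\varepsilon\andSep k^2+e_{11}\geq2\delta^2.
\]
The image of $k$ in $M_n(\CC)$ is at most $-\varepsilon$.
Hence $k_+$ and $c:=(\delta-|k|)_+$ belong to $M_n(B)$.
Set $y':=[(k-\delta/2)_+]$ and $y:=[k_+]$.
By \eqref{eq:mono}, we have $x_1\leq y'\ll y\leq x_3$, and functional calculus gives $y\leq y'+[c]$.
Finally,
\[
ce_{11}c\geq c(2\delta^2-k^2)c\geq\delta^2c^2.
\]
Thus $c\precsim e_{11}c^2e_{11}$.
The latter is an element of $B$, and so $[c]\leq d$.
\end{proof}

\begin{cor}
\label{cor:thin}
Let $A$ be a separable, simple \ca{} of stable rank one.
Then the elements with thin boundary are sup-dense in $\Cu(A)$.
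\end{cor}
\begin{proof}
Let $(d_n)_{n\geq1}$ run through the nonzero elements of a countable sup-dense set.
Given $y_0'\ll y_0$, use Theorem~\ref{thm:thin} to choose $y_{n-1}'\ll y_n'\ll y_n\ll y_{n-1}$ with $y_n\leq y_n'+d_n$.
Then $y:=\sup_n y_n'$ satisfies $y_0'\leq y\ll y_0$, and $y\ll y_n\leq y+d_n$ for all $n\geq1$.
Every nonzero element dominates some $d_n$, so $y$ has thin boundary.
\end{proof}

The analogous statement in which boundaries are only required to be small in trace is due to Fu \cite{Fu25}.
If $A$ is stably projectionless, the conclusion of Corollary~\ref{cor:thin} is equivalent to $\Cu(A)$ having covering dimension zero \cite{TV22}.
The cancellation and complementation arguments in the next proof follow the study of thin boundaries in \cite{TV22}, where their relation to divisibility and interpolation also appears.

\begin{thm}
\label{thm:structure}
Let $S\ncong\NNbar$ be a countably based, simple, weakly cancellative \CuSgp{} satisfying \textup{(O5)} and \textup{(O6)}, in which the elements with thin boundary are sup-dense.
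Then $S\cong\Lambda(G,H)$ for a countable, atomless, simple Riesz group $G$ and a subgroup $H$.
\end{thm}
\begin{proof}
By Glimm halving, the elements with thin boundary form a submonoid.
It contains a countable, sup-dense submonoid $T$, and necessarily $S_c\subseteq T$.
If $x\in T$ and $t\neq0$, then $x\leq x'+t$ for some $x'\ll x$.
We write $x\prec y$ if $x+t\leq y$ for some $t\neq0$.
For $x\in T$, this implies $x\ll y$.

\emph{Step 1: The group.}
Let $x,y,z\in T$ satisfy $x+z\prec y+z$.
Choose $0\neq t'\ll t$ with $x+z+2t\leq y+z$.
Then $x+t'+z\ll y+z$, and weak cancellation gives $x\prec y$.
In particular, $z\prec z$ never holds.
Let $G_0$ be the Grothendieck group of $T$, with canonical map $x\mapsto\bar x$.
By the above, we obtain a well-defined order on $G_0$ by declaring
\[
\bar x<\bar y\quad\text{if and only if}\quad x\prec y.
\]
Note that $x\leq y$ in $T$ implies $\bar x<\bar y+\bar t$ for every nonzero $t\in T$.
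Given $g>0$ and $k\in\NN$, Glimm halving provides a nonzero $t\in T$ with $k\bar t<g$.
Since every element of $T$ is dominated by a multiple of $t$, the group $G_0$ is simple.

\emph{Step 2: If $0\leq g<g'$ in $G_0$, then $g<\bar y<g'$ for some $y\in T$.}
Choose a nonzero $t\in T$ with $4\bar t<g'-g$, and write $g+2\bar t=\bar a-\bar b$.
Then $b\leq a$.
Choose $b'\ll b$ with $b\leq b'+t$, and use (O5) to find $c$ with $b'+c\leq a\leq b+c$.
Since $a\ll b+c+t$, there is $y\in T$ with $y\leq c$ and $a\leq b+y+t$.
We also have $b+y\leq a+t$.
Hence $g<\bar y<g+4\bar t$.

\emph{Step 3: $G_0$ has strict interpolation.}
Let $g_1,g_2<h_1,h_2$.
Choose a nonzero $t\in T$ such that $e:=\bar t$ satisfies $g_i+8e<h_j$ for all $i,j$.
After a translation, $g_1=-e$.
By Step~2, there are $a,b,c\in T$ with
\begin{gather*}
h_1-2e<\bar a<h_1-e,\qquad h_2-2e<\bar b<h_2-e,\\
h_1-g_2-5e<\bar c<h_1-g_2-4e.
\end{gather*}
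Then $\bar b+\bar c-\bar a>h_2-g_2-6e>0$, so $a\leq b+c$.
Choose $a'\ll a''\ll a$ with $a\leq a'+t$.
Applying (O6) to $a''\ll a\leq b+c$, we find $z\in T$ with $z\leq a,b$ and $a'\leq z+c$.
It follows that
\[
\bar z>-e=g_1,\quad
\bar z>\bar a-\bar c-2e>g_2,\quad
\bar z<\bar a+e<h_1,\quad
\bar z<\bar b+e<h_2.
\]

\emph{Step 4: The isomorphism.}
By weak cancellation and (O5), the monoid $S_c$ is cancellative, and $x\leq y$ in $S_c$ implies $y=x+c$ for some $c\in S_c$.
Let $K$ be its Grothendieck group.
Order $G:=G_0\oplus K$ by declaring $(g,k)>0$ if and only if $g>0$.
This is a countable, atomless, simple Riesz group.
Let $H$ be generated by the elements $\hat x:=(\bar x,x)$ with $x\in S_c$.
Then $x\mapsto\hat x$ is an order-isomorphism of $S_c$ onto $H\cap G^+$.

Let $x\in S$ be noncompact, and let $x'\ll x''\ll x'''\ll x$.
By (O5), there is $c$ with $x''+c\leq x\leq x'''+c$, and necessarily $c\neq0$.
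Hence $x'\prec y\ll x$ for some $y\in T$.
It follows that $x$ is the supremum of a $\prec$-increasing sequence $(x_n)_n$ in $T$.
We let $\psi(x)$ be the interval generated by the elements $(\bar x_n,0)$.
For compact $x$, we set $x_n:=x$ and $\psi(x):=\dn\hat x$.

If $x$ and $y$ are not both compact, then each of $x\leq y$ and $\psi(x)\subseteq\psi(y)$ is equivalent to the statement that for every $n$ there is $m$ with $x_n\prec y_m$.
Thus $\psi\colon S\to\Lambda(G,H)$ is a well-defined order-embedding.
The supremum of a $\prec$-increasing sequence in $T$ is never compact, and the interval generated by a strictly increasing sequence in $G$ depends only on the first coordinates.
Hence $\psi$ is additive.
Finally, an interval without a largest element is generated by a strictly increasing sequence in $G^+$, so it lies in the image of $\psi$ by Step~2.
\end{proof}

\section{Linear inequalities in simple Riesz groups}
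\label{sec:farkas}

Throughout this section, $G$ is an atomless, simple Riesz group.
We show that a finite system of strict inequalities with integer coefficients can be solved in $G$ as soon as the obvious necessary conditions hold.
We use Gordan's lemma in the following form: a submonoid of a finitely generated abelian group that is defined by finitely many integral, homogeneous, nonstrict linear inequalities is finitely generated.

\begin{lma}
\label{lma:halve}
Let $y\geq0$ and $e>0$ in $G$.
Then $y=2y'+r$ with $y'\geq0$ and $0\leq r\leq e$.
\end{lma}
\begin{proof}
By Riesz decomposition, $y$ is a finite sum of elements of $[0,e]$.
By induction, it suffices to treat $y=y_1+y_2$ with $y_1,y_2\in[0,e]$.
Choose $y'$ with $0,y-e\leq y'\leq y_1,y_2$.
Then $0\leq y-2y'\leq y-y'\leq e$.
\end{proof}

\begin{thm}
\label{thm:farkas}
Let $F\subseteq G\times\ZZ^d$ be finite.
Assume that $g>0$ whenever $(g,0)$ is a nonempty sum of elements of $F$, with repetitions allowed.
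Then there is $m\in G^d$ such that $g+k\cdot m>0$ for all $(g,k)\in F$.
\end{thm}
\begin{proof}
We call such an $m$ a solution of $F$.
Assume first that $d=1$.
For a finite set $E\subseteq G\times\ZZ$, let $E'$ consist of the pairs $(g,k/2)$ for $(g,k)\in E$ with $k$ even, and of the pairs $(g+g',(k+k')/2)$ for $(g,k),(g',k')\in E$, not necessarily distinct, with $k$ and $k'$ odd.

\emph{Claim: If $E'$ has a solution $z$, then $E$ has a solution.}
To each $(g,2l+1)\in E$ associate $x:=-g-lz$, and list these elements as $(x_i)_i$.
Since $z$ solves $E'$, we have $x_i+x_j<z$ for all $i,j$.
Choose successively $m_0$ and $m_1$ with
\[
x_i<m_0<z-x_j\andSep x_i<m_1<m_0,\ z-m_0
\]
for all $i,j$.
(If there are no $x_i$, use that $G$ is directed.)
Then $z-2m_1>0$.
Let $K\geq1$ bound $|k|$ for $(g,k)\in E$.
Choose $e>0$ such that $Ke<m_1-x_i$ for all $i$, and $Ke<g+lz$ for all $(g,2l)\in E$.
By Lemma~\ref{lma:halve}, there is $m\geq m_1$ with $2m=z-r$ and $0\leq r\leq e$.
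For $(g,2l)\in E$ we get $g+2lm=(g+lz)-lr>0$.
For $(g,2l+1)\in E$, with associated element $x_i$, we get $g+(2l+1)m=(m-x_i)-lr>0$.
This proves the claim.

We may assume that $F=\{(g_i,k_i)\}_i$ is nonempty with all $k_i\neq0$.
By the claim, it suffices to solve the $n$-th iterate $F^{(n)}$ of the above operation for some $n$.
Set $K:=\max_i|k_i|$ and $N:=\prod_i|k_i|$.
If $k_i>0>k_j$, then $-(N/k_i)g_i<(N/|k_j|)g_j$ by assumption.
Let $z_0$ strictly interpolate these two families (or strictly bound one of them, if the other is empty).
Then
\[
d_i:=Ng_i+k_iz_0>0\quad\text{for all } i.
\]
We show that $z:=\lfloor2^n/N\rfloor z_0$ solves $F^{(n)}$ for large $n$.

An element of $F^{(n)}$ has the form $(\sum_i n_ig_i,k)$, where the $n_i\in\NN$ are not all zero, $\sum_i n_ik_i=2^nk$, and $|k|\leq K$.
If $k=0$, the required inequality holds by assumption.
Otherwise, $\sum_i n_i\geq2^n/K$.
Writing $n_i=Nq_i+r_i$ with $0\leq r_i<N$, we have
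\[
\sum_i n_ig_i+kz=\sum_i q_id_i+\Big(\sum_i r_ig_i+cz_0\Big),
\]
where the integer $c:=k\lfloor2^n/N\rfloor-\sum_i q_ik_i$ satisfies $|c|\leq K+\sum_i|k_i|$.
The term in parentheses lies in a finite set that does not depend on $n$.
Thus, ($*$) in~\ref{pgr:groups} completes the case $d=1$.

For $d>1$ we use induction.
By Gordan's lemma, there are finitely many nonempty formal sums of elements of $F$ with last coordinate zero that generate all such sums.
They form a system in $d-1$ unknowns that satisfies the assumption.
Substituting a solution of it into $F$ gives a system in one unknown that satisfies the assumption as well.
\end{proof}

We need a version with infinitely many inequalities.
The point is that all but finitely many of them can be verified on states.
For a finitely generated abelian group $\Gamma$, set $\Gamma^*:=\Hom(\Gamma,\RR)$.

\begin{prp}
\label{prp:extend}
Let $\Gamma$ be a finitely generated abelian group, and let $\theta\colon\Gamma\to G$ be a homomorphism.
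Let $\Gamma_1=\Gamma\oplus\ZZ^d$, let $\Omega\subseteq\Gamma_1^*$ be an open convex cone, and let $P\subseteq\Gamma_1$ be a submonoid on which all elements of $\Omega$ are nonnegative.
Assume that $\theta(P\cap\Gamma)\subseteq G^+$ and that, for every state $s$, the map $s\theta$ is nonzero and extends to an element of $\Omega$.

Then $\theta$ extends to a homomorphism $\theta_1\colon\Gamma_1\to G$ such that $\theta_1(P)\subseteq G^+$ and $s\theta_1\in\Omega$ for every state $s$.
\end{prp}
\begin{proof}
Every point of $\Omega$ is interior to a cone spanned by finitely many integer-valued elements of $\Omega$.
The restriction $\Gamma_1^*\to\Gamma^*$ is open and the state space is compact.
Hence there are integer-valued $\lambda_1,\ldots,\lambda_n\in\Omega$, spanning a closed cone $\Omega_0$, such that every $s\theta$ extends to an interior point of $\Omega_0$.
Set
\[
N:=\{x\in\Gamma_1:\lambda_j(x)\geq0\text{ for all }j\}\andSep |x|:=\sum_j\lambda_j(x).
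\]
Then $P\subseteq N$, and the monoids $N$ and $N\cap\Gamma$ are finitely generated.
Since the $\lambda_j$ span $\Gamma_1^*$, the sets $\{x\in N:|x|\leq R\}$ are finite, and $x\in N$ satisfies $|x|=0$ if and only if it is a torsion element.

If $x\in N\cap\Gamma$ and $|x|>0$, then $s\theta(x)>0$ for all $s$, so some multiple of $\theta(x)$ is $>0$.
Apply this to the generators of $N\cap\Gamma$.
Division with remainder and ($*$) give $R\geq1$ such that $\theta(x)>0$ for all $x\in N\cap\Gamma$ with $|x|\geq R$.
Set
\[
N_0:=\{x\in P:|x|>0\}\cup\{x\in N:|x|\geq R\}.
\]
This set is closed under addition, and $\theta(x)>0$ for all $x\in N_0\cap\Gamma$.
If $L$ bounds $|\cdot|$ on a finite generating set of $N$, then every element of $N_0$ is a sum of elements of the finite set $\{x\in N_0:|x|\leq2R+L\}$.
Theorem~\ref{thm:farkas}, applied to the image of this finite set in $G\times\ZZ^d$, gives an extension $\theta_1$ with $\theta_1(x)>0$ for all $x\in N_0$.

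The torsion elements of $P$ belong to $\Gamma$, and so $\theta_1(P)\subseteq G^+$.
For a state $s$, the map $s\theta_1$ is nonnegative on $N$, so it lies in $\Omega_0$ by duality for rational cones.
Being nonzero, it lies in $\Omega$.
\end{proof}

\section{Adjoining partial isometries}
\label{sec:adjoin}

In this section, $A$ is a unital, separable, RFD \ca.
We study two ways of adjoining a partial isometry to $A$.
The first will produce stable rank one and equivalences of projections, and the second will produce Cuntz subequivalences.
The model is Bergman's analysis of universal ring constructions \cite{Ber74}.
His combinatorial arguments are replaced by Higman's linearization trick and by a separation argument of the kind used for noncommutative Positivstellens\"atze \cite{HM04} and for the S-procedure in control theory.

\begin{dfn}
\label{dfn:datum}
A \emph{datum} consists of projections $p,q\in A$ together with either
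\begin{itemize}
\item[(I)] an element $f\in qAp$; or
\item[(II)] positive elements $a,c\in pAp$, in which case we require $q=p$.
\end{itemize}
For $t>0$ and positive $b$, write $b_t:=(b-t)_+$.
If $f=v|f|$ is the polar decomposition, set $f_t:=v|f|_t\in A$.
We say that $w$ \emph{satisfies $R(t)$} if $w^*w=p$, $ww^*=q$ and
\[
w|f|_t=f_t\ \text{ in case (I)},\qquad c_twa_t=0\ \text{ in case (II)}.
\]
Note that $R(t)$ implies $R(t')$ for $t'>t$.

A finite-dimensional representation $\pi$ of $A$ has \emph{room $n$} if $\rk\pi(p)=\rk\pi(q)$ and, in case~(II), $\rk\pi(p)\geq\rk\pi(a)+\rk\pi(c)+n$.
The datum is \emph{solvable} if, for every $n$, every finite-dimensional representation is contained in one with room $n$.
\end{dfn}

\begin{thm}
\label{thm:adjoin}
Given a solvable datum and $t_0>0$, there is a separable, RFD \ca{} $A'$ that contains $A$ unitally and contains an element satisfying $R(t_0)$, such that:
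\begin{enumerate}
\item
Every finite-dimensional representation of $A$ with room $0$ extends to $A'$.
\item
Let $e$ be a projection and $b$ a positive element over $A$ with $[e]\leq[b]$ in $\Cu(A')$.
Then there are $i,j,k,i',j'\in\NN$ with $i'+j'=i+j+k$ and
\[
[e]+i'[p]+j'[q]\leq[b]+i[p]+j[q]+k([a]+[c])\quad\text{in }\Cu(A).
\]
In case \textup{(I)}, we have $k=0$ and the last term is absent.
\item
The map $K_0(A)\to K_0(A')$ is surjective.
\end{enumerate}
\end{thm}

Statement~(3) is in the spirit of the exact sequence for free products amalgamated over a finite-dimensional algebra \cite{Tho03}.
The proof is given at the end of the section.

\begin{pgr}
\label{pgr:construction}
Let $\mathcal{A}$ be the unital $^*$-algebra generated by $A$ and an element $w=qwp$ subject to $w^*w=p$ and $ww^*=q$.
For a matrix $x$ over $\mathcal{A}$, let $\|x\|_t$ be the supremum of its norms in the finite-dimensional representations satisfying $R(t)$.
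This is a bounded, increasing function of $t$.
The matrices over $\mathcal{A}$ are separable for the seminorm $\sup_t\|\cdot\|_t$, and a monotone function has countably many discontinuities.
We can therefore fix $t\in(0,t_0)$ at which all these functions are continuous.

Let $A'$ be the Hausdorff completion of $\mathcal{A}$ for $\|\cdot\|_t$.
It is separable and RFD, and $w$ satisfies $R(t)$ in $A'$.
In a representation of $A$ with room $0$, linear algebra provides an operator satisfying $R(t)$.
This proves~(1).
Since the datum is solvable and $A$ is RFD, it also shows that $A\to A'$ is injective.

Define subalgebras of $M_2(A')$ with unit $p\oplus q$ by
\[
C:=\begin{cases}
C^*(p\oplus0,\,0\oplus q,\,f_te_{21}), &\text{in case (I)},\\
C^*(p,a_t)\oplus C^*(p,c_t), &\text{in case (II)},
\end{cases}
\qquad D:=C^*(C,we_{21}).
\]
In a representation of $A$ on $\Hil$, the algebra $M_N(C)$ acts on $N$-tuples of pairs $(\xi_j,\eta_j)\in p\Hil\oplus q\Hil$.
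We regard such a tuple as a pair of linear maps $\xi\colon\CC^N\to p\Hil$ and $\eta\colon\CC^N\to q\Hil$, and we write $\|\cdot\|_2$ for the Hilbert-Schmidt norm.
\end{pgr}

\begin{dfn}
A \emph{multiplier} is a self-adjoint element $\Phi\in M_N(C)$ whose quadratic form is, in cases (I) and (II) respectively,
\begin{align*}
&\Tr\big(K(\xi^*\xi-\eta^*\eta)\big)+r\big\||f|_t\xi-f_t^*\eta\big\|_2^2,\\
&\Tr\big(K(\xi^*\xi-\eta^*\eta)\big)+\Tr\big(L(\xi^*\beta(a)\xi+\eta^*\beta(c)\eta-\eta^*\eta)\big).
\end{align*}
Here $K=K^*$ and $L\geq0$ belong to $M_N(\CC)$, $r\geq0$, and $\beta\colon[0,\infty)\to[0,1]$ is continuous and vanishes on $[0,t]$.
\end{dfn}

\begin{lma}
\label{lma:multiplier}
Let $\Phi\in M_N(C)$ be a multiplier.
\begin{enumerate}
\item
In every representation of $A'$, the form of $\Phi$ is $\leq0$ on the pairs $(\xi,w\xi)$.
\item
We have $[\Phi_+]\leq i[p]+j[q]+k([a]+[c])$ in $\Cu(A)$ for some $i,j,k\in\NN$ with $i+j+k=N$, where $k=0$ in case \textup{(I)}.
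\end{enumerate}
\end{lma}
\begin{proof}
(1) In case~(I) we have $f_t^*w=|f|_t$.
In case~(II), the positive contractions $\beta(a)$ and $w^*\beta(c)w$ are orthogonal, so their sum is at most $p$.

(2) Consider case~(I).
Diagonalizing $K$, we reduce to $N=1$ and $K\in\RR$.
If $e\leq p\oplus q$ is a projection with $e\Phi e\leq0$, then for every $\varepsilon>0$ the element $\Phi-\varepsilon$ is dominated by a multiple of $(p\oplus q)-e$.
By \eqref{eq:mono}, we then have $\Phi_+\precsim(p\oplus q)-e$.

The contraction $y:=v\min(|f|/t,1)\in qAp$ satisfies $f_t^*y=|f|_t$ and $|f|_ty^*=f_t^*$.
If $K\leq0$, the form of $\Phi$ is $\leq0$ on the graph $\eta=y\xi$.
The complement of the projection onto this graph is equivalent to $q$, so $[\Phi_+]\leq[q]$.
If $K\geq0$, the graph $\xi=y^*\eta$ gives $[\Phi_+]\leq[p]$.

In case~(II), let $i:=\rk K_+$ and $j:=\rk(K+L)_-$.
Since $K\leq K+L$, we have $k:=N-i-j\geq0$.
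Up to transposing $K$ and $L$, the element $\Phi_+$ is the direct sum of the images of the functions
\[
s\mapsto(K+sL)_+\andSep s\mapsto(-K-L+sL)_+
\]
under the unital maps $C([0,1])\to pAp$ given by $\beta(a)$ and by $\beta(c)$.
The first function has rank $i$ at $0$, and rank at most $N-j=i+k$ everywhere.
The second has rank $j$ at $0$, and rank at most $N-i=j+k$ everywhere.
Cuntz comparison over $C([0,1])$ is determined by pointwise ranks \cite{APS11}, and the estimate follows.
\end{proof}

Let $W\in M_N(D)$ be the positive element with quadratic form $\|w\xi-\eta\|_2^2$.
The next result replaces $W$ by an element over $A$.

\begin{prp}
\label{prp:certificate}
Let $E$ be a projection over $A$, let $y=EyE$ be positive over $A$, and let $Z$ be a matrix over $A$ that maps the range of $E$ to that of $(p\oplus q)^{\oplus N}$, with $Z=ZE$.
If $y+Z^*WZ$ is positive definite on $E$, then so is $y+Z^*\Phi Z$ for some multiplier $\Phi$.
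\end{prp}
\begin{proof}
Apply the continuity at $t$ to $\mu E-(y+Z^*WZ)$ for a large scalar $\mu$.
We obtain $t'>t$ and $\delta>0$ such that
\begin{equation}
\label{eq:lower}
y+Z^*WZ\geq\delta E
\end{equation}
in every finite-dimensional representation satisfying $R(t')$.
In case~(II), fix $\beta$ equal to $1$ on $[t',\infty)$.
The multipliers then form a convex cone.

Suppose that none of them works.
By the Hahn-Banach theorem, there is a state $\omega$ on the corner defined by $E$ with $\omega(y+Z^*\Phi Z)\leq0$ for all $\Phi$.
Thus $\omega(y)=0$ and $\omega(Z^*\Phi Z)\leq0$.
The vector states of finite-dimensional representations form a convex set that detects positivity, so they are weak$^*$-dense; compare \cite{EL92}.
Hence $\omega$ is the limit of states given by unit vectors $\zeta_n$ in the range of $E$, in finite-dimensional representations of $A$ on spaces $\Hil_n$.
We may assume that these have room $N$.

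Set $(\xi_n,\eta_n):=Z\zeta_n$.
We will construct operators $w_n$ on $\Hil_n$ that satisfy $R(t')$ and $\|w_n\xi_n-\eta_n\|_2\to0$.
Since $\omega(y)=0$, this contradicts \eqref{eq:lower}.
We drop the index $n$, and write $\approx$ for a difference that tends to zero.
Since $K$ is arbitrary, we have $\xi^*\xi\approx\eta^*\eta$.

We use the following fact.
If $\alpha$ and $\gamma$ map $\CC^N$ into Hilbert spaces of the same finite dimension, then there is a unitary $U$ with $\|U\alpha-\gamma\|_2\leq\||\alpha|-|\gamma|\|_2$.
Indeed,
\[
\max_U\operatorname{Re}\Tr(U\alpha\gamma^*)=\|\alpha\gamma^*\|_1=\||\alpha||\gamma|\|_1\geq\Tr(|\alpha||\gamma|).
\]
So, for bounded sequences, $\alpha^*\alpha\approx\gamma^*\gamma$ implies $U\alpha\approx\gamma$ for suitable unitaries.

\emph{Case (I).}
Let $P$ and $Q$ be the support projections of $|f|_{t'}$ and $|f^*|_{t'}$ on $\Hil$.
Taking $K=0$ and $r=1$ gives $|f|_t(\xi-v^*\eta)\approx0$.
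Since $|f|_t\geq(t'-t)P$, we get $vP\xi\approx Q\eta$.
Therefore $\xi^*(p-P)\xi\approx\eta^*(q-Q)\eta$.
The projections $p-P$ and $q-Q$ have the same rank, so there is a unitary $U$ between their ranges with $U(p-P)\xi\approx(q-Q)\eta$.
Take $w:=vP+U$.

\emph{Case (II).}
Let $P\leq\beta(a)$ and $Q\leq\beta(c)$ be the support projections of $a_{t'}$ and $c_{t'}$ on $\Hil$.
Since $L\geq0$ is arbitrary, the matrix
\[
\rho:=\xi^*\xi-\xi^*P\xi-\eta^*Q\eta
\]
satisfies $\rho\approx\rho_+$.
We have $m:=\rk p-\rk P-\rk Q\geq N$.
Consider the map
\[
\sigma:=(P\xi,\,Q\eta,\,\rho_+^{1/2})\colon\CC^N\to\Hil':=P\Hil\oplus Q\Hil\oplus\CC^m.
\]
We have
\[
\xi^*(p-P)\xi\approx\eta^*Q\eta+\rho_+\andSep
\eta^*(p-Q)\eta\approx\xi^*P\xi+\rho_+.
\]
Hence there are unitaries $U,V\colon p\Hil\to\Hil'$ with $U\xi\approx\sigma\approx V\eta$, where $U$ maps $P\Hil$ identically onto the first summand and $V$ maps $Q\Hil$ identically onto the second.
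Then $w:=V^*U$ satisfies $QwP=0$ and $w\xi\approx\eta$.
\end{proof}

\begin{pgr}
\label{pgr:linear}
Let $x\in M_n(\mathcal{A})$.
To compute $x\zeta$ in a representation, one applies $w$ or $w^*$ a finite number $N$ of times.
Calling the successive results $o_1,\ldots,o_N$, we have
\[
o_j=w_j\ell_j(\zeta,o_1,\ldots,o_{j-1})\andSep x\zeta=X(\zeta,o),
\]
where $w_j\in\{w,w^*\}$, and where $\ell_j=w_j^*w_j\ell_j$ and $X$ are matrices over $A$.
Set $O:=\bigoplus_j w_jw_j^*$.
This is a direct sum of $N$ projections, each equal to $p$ or $q$, and we also view it as a diagonal projection in $M_N(C)$.

Now let $o$ be a free variable in the range of $O$.
Define a matrix $Z$ over $A$, with $Z(\zeta,o)=(\xi,\eta)$, and an element $\Delta\in OM_N(D)$ by
\begin{align*}
(\xi_j,\eta_j)&:=(\ell_j(\zeta,o),o_j), & \Delta(\xi,\eta)_j&:=\eta_j-w\xi_j, &&\text{if } w_j=w;\\
(\xi_j,\eta_j)&:=(o_j,\ell_j(\zeta,o)), & \Delta(\xi,\eta)_j&:=\xi_j-w^*\eta_j, &&\text{if } w_j=w^*.
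\end{align*}
Then $\Delta^*\Delta=W$.
Write $X=(X_0,X_1)$ and $\Delta Z=(T_0,T_1)$ according to the variables $\zeta$ and $o$.
The matrix $T_1$ is unipotent and lower triangular on $O$, and $\Delta Z(\zeta,o)=0$ implies $X(\zeta,o)=x\zeta$.
Consequently,
\begin{equation}
\label{eq:factor}
\begin{pmatrix} X\\ \Delta Z\end{pmatrix}
=\begin{pmatrix} 1 & X_1T_1^{-1}\\ 0 & O\end{pmatrix}
\begin{pmatrix} x & 0\\ 0 & O\end{pmatrix}
\begin{pmatrix} 1 & 0\\ T_0 & T_1\end{pmatrix}.
\end{equation}
\end{pgr}

\begin{lma}
\label{lma:CD}
We have $K_1(C)=0$, and the image of $K_0(D)$ in $K_0(A')$ is contained in that of $K_0(A)$.
\end{lma}
\begin{proof}
A \ca{} generated by a self-adjoint element, with or without a unit, has trivial $K_1$-group.
This settles the first assertion in case~(II).
In case~(I), the element $f_te_{21}$ generates an ideal of $C$ that is isomorphic to $M_2(C^*(|f|_t))$ and has finite codimension.

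We have $D\cong M_2(C^*(p,h))$, with $h:=|f|_t$ in case~(I) and $h:=a_t-w^*c_tw$ in case~(II).
Thus $K_0(D)$ is generated by $[p]$ and by the projections in $C^*(h_+)$ and $C^*(h_-)$.
Both $h_+$ and $wh_-w^*$ belong to $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:adjoin}]
It remains to prove (2) and (3).

(2) Choose a square matrix $x$ over $\mathcal{A}$ with $ex^*bxe\geq e/2$, and linearize it as in~\ref{pgr:linear}.
Restrict $X$ and $Z$ to $E:=e\oplus O$.
If a vector $(\zeta,o)$ in the range of $E$ is annihilated by $X^*bX+Z^*WZ$, then $\Delta Z(\zeta,o)=0$ and $bx\zeta=0$, whence $\zeta=0$ and $o=0$.
So this element is positive definite on $E$.
By Proposition~\ref{prp:certificate}, the same holds for $X^*bX+Z^*\Phi Z$, for some multiplier $\Phi$.
Hence $[e]+[O]\leq[b]+[\Phi_+]$ in $\Cu(A)$, and Lemma~\ref{lma:multiplier}(2) applies.

(3) For a loop $(y(z))_{z\in\TT}$ of invertible maps between the ranges of two fixed projections, let $\langle y\rangle$ be the $K_0$-class that corresponds to $z\mapsto y(1)^{-1}y(z)$ under Bott periodicity.
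This class is natural, homotopy invariant, and additive for direct sums and for compositions.

Let $e\in M_n(A')$ be a projection, and choose $x\in M_n(\mathcal{A})$ with $\|x-e\|<1/2$.
The loop $1+(z-1)x$ is invertible and has class $[e]$.
Linearizing $x$ gives a linearization of this loop in which only $X=X(z)$ depends on $z$.
Set
\[
Y:=\begin{pmatrix}X\\ Z\end{pmatrix}\andSep\Delta':=1_n\oplus\Delta.
\]
By \eqref{eq:factor}, the loop $\Delta'Y$ is invertible on $1_n\oplus O$, and $\langle\Delta'Y\rangle=[e]$.

Apply Proposition~\ref{prp:certificate} to $X(z)^*X(z)+Z^*WZ$ for each $z$.
A multiplier that works at $z$ also works nearby.
A partition of unity thus gives a loop $\Phi$ of convex combinations of multipliers such that $X^*X+Z^*\Phi Z$ is positive definite.
For small $\delta>0$, the loop $\Psi:=1_n\oplus(\Phi-\delta1_{M_N(C)})$ has the following properties, the second by Lemma~\ref{lma:multiplier}(1):
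\[
Y^*\Psi Y\text{ is positive definite},\qquad\Psi\leq-\delta\text{ on }\ker\Delta'.
\]

In any representation, a vector in $\ker\Psi$ can be written as $\omega_1+\omega_2$, with $\omega_1$ in the range of $Y$ and $\omega_2\in\ker\Delta'$.
The form of $\Psi$ takes the same value at $\omega_1$ and at $\omega_2$, which forces $\omega_1=\omega_2=0$.
So $\Psi$ is invertible.
Its positive spectral projection is $Q=1_n\oplus Q_0$, with $Q_0\in M_N(C(\TT,C))$.

For $s\in[0,1]$, set $Y_s:=(Q+s(1-Q))Y$.
Then $Y_s^*\Psi Y_s\geq Y^*\Psi Y$, so $\Delta'Y_s$ is injective in every representation, and hence left invertible.
It is invertible for $s=1$, and therefore for all $s$.
Thus $\Delta'Y$ is homotopic to
\[
\Delta'Y_0=(1_n\oplus\Delta Q_0)(QY).
\]
The first factor is surjective, and it is injective on the range of $Q$ because $\Psi$ is positive definite there.
So both factors are invertible.
Note that $\Delta Q_0$ is a loop over $D$, and $QY$ is a loop over $A$.

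Since $K_1(C)=0$, the loop $Q_0$ is stably equivalent over $C(\TT,C)$ to the constant projection $Q_0(1)$.
Add identity matrices over $C$ to both factors, and insert this equivalence and its inverse between them.
The factors become loops between fixed projections.
Hence $[e]$ is the sum of a class from $K_0(D)$ and a class from $K_0(A)$, and Lemma~\ref{lma:CD} finishes the proof.
\end{proof}

\section{Labelled \texorpdfstring{$C^*$}{C*}-algebras and realization}
\label{sec:realization}

We now fix a countable, atomless, simple Riesz group $G$ and a subgroup $H$.
Since $H$ need not contain an element $>0$, we introduce an auxiliary unit.
Replacing $G$ by $G\oplus\ZZ$, with $(g,n)>0$ if and only if $g>0$, does not change $\Lambda(G,H)$.
We may thus assume that there are a homomorphism $\nu\colon G\to\ZZ$ vanishing on $H$ and an element $u>0$ with $\nu(u)=1$.
Set $\tilde H:=H+\ZZ u$, so that $H=\tilde H\cap\ker\nu$.

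\begin{dfn}
A \emph{labelled algebra} consists of:
\begin{itemize}
\item a nonzero, unital, separable, RFD \ca{} $A$ with $K_0(A)$ finitely generated;
\item a homomorphism $\kappa\colon K_0(A)\to\tilde H$;
\item a finite-dimensional representation $\chi$ of $A$ that induces $\nu\kappa\colon K_0(A)\to\ZZ$;
\item a finite family $(a_i,g_i)_{i\in I}$ in $A_+\times G$, whose members are called \emph{labels}.
\end{itemize}
A \emph{bound} is a label, or a pair $(p,\kappa[p])$ for a projection $p\in A$.
An \emph{extension} is a labelled algebra $A'\supseteq A$, possibly with a different unit, such that $\kappa'$ is compatible with $\kappa$, all labels are retained, and $\chi'|_A=\chi\oplus0$.
\end{dfn}

A bound $(a,g)$ should be read as the requirement that $a$ have size at most $g$.

\begin{dfn}
Given a labelled algebra, set $\Gamma:=K_0(A)\oplus\ZZ^I$, with basis $(\epsilon_i)_i$ of $\ZZ^I$.
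Let $\theta\colon\Gamma\to G$ extend $\kappa$ by $\theta(\epsilon_i):=g_i$.

Let $\Gamma^+$ be the monoid of pairs $([q]-[p],k)$, where $k\in\NN^I$ and $p,q$ are projections over $A$ with
\[
[p]\leq[q]+\sum_i k_i[a_i]\quad\text{in }\Cu(A).
\]
Let $\mathcal{R}$ be the monoid of those $\lambda\in\Hom(\Gamma,\ZZ)$ that are \emph{witnessed} by a finite-dimensional representation $\pi$, in the sense that $\pi$ induces $\lambda$ on $K_0(A)$ and $\rk\pi(a_i)\leq\lambda(\epsilon_i)$ for all $i$.
Let $\Omega\subseteq\Gamma^*$ be the interior of the convex cone spanned by $\mathcal{R}$.

The labelled algebra is \emph{admissible} if
\begin{itemize}
\item[(A1)] $\theta(\Gamma^+)\subseteq G^+$; and
\item[(A2)] $s\theta\in\Omega$ for every state $s$ of $G$.
\end{itemize}
\end{dfn}

Elements of $\mathcal{R}$ are nonnegative on $\Gamma^+$.
In particular, $0\notin\Omega$, as $[1]\in\Gamma^+$ has infinite order.
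By Carath\'eodory's theorem, every rational point of $\Omega$ has a positive multiple in $\mathcal{R}$.
The algebra $\CC$, with $\kappa[1]=u$ and no labels, is admissible.
If $A$ is admissible, then $M_2(A)$ is an admissible extension via the corner embedding.
We need three further kinds of extension.

\begin{lma}
\label{lma:summand}
Let $A$ be admissible.
Let $\gamma\in\tilde H$ satisfy $\nu(\gamma)\geq0$, and let $0\leq g'<g$ with $g'<\gamma$.
Then $A\oplus C([0,1])$ is an admissible extension, where the unit of $C([0,1])$ is sent to $\gamma$, the identity function $\iota$ gives new labels $(\iota,g)$ and $(1-\iota,\gamma-g')$, and $\chi$ is extended by $\nu(\gamma)$ copies of the evaluation at $0$.
\end{lma}
\begin{proof}
For a direct sum, the sets $\Gamma^+$ and $\Omega$ are products.
So it suffices to consider $C([0,1])$, for which $\Gamma=\ZZ^3$.
If $(m,k,l)\in\Gamma^+$ and $n:=\min(k,l)$, then evaluation at the endpoints gives $m+n\geq0$.
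Hence
\[
\theta(m,k,l)=(m+n)\gamma+n(g-g')+(k-n)g+(l-n)(\gamma-g')\geq0.
\]
The monoid $\mathcal{R}$ contains $(1,1,0)$, $(1,0,1)$, $(0,1,0)$ and $(0,0,1)$.
Thus $\Omega$ contains every $(r_0,r_1,r_2)\in(0,\infty)^3$ with $r_1+r_2>r_0$, and (A2) follows.
\end{proof}

\begin{lma}
\label{lma:cut}
Let $A$ be admissible, let $p\in A$ be a projection, let $b\in(pAp)_+$, and let $\varepsilon>0$.
Then an admissible extension has bounds $(a_+,g_+)$ and $(a_-,g_-)$, with $a_\pm\in pAp$, such that:
\begin{enumerate}
\item $(b-2\varepsilon)_+\precsim a_+\precsim b$, and $b+a_-$ is invertible in $pAp$.
\item $g_++g_-\leq\kappa[p]$, with equality only if $a_+$ is a projection and $g_+=\kappa[a_+]$.
\end{enumerate}
We call such a pair of bounds a \emph{cut} for $(p,b,\varepsilon)$.
\end{lma}
\begin{proof}
If the spectrum of $b$ misses $(\varepsilon,2\varepsilon)$, use the spectral projection $a_+$ of $b$ for $[2\varepsilon,\infty)$, and $a_-:=p-a_+$.

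Otherwise, set $a_+:=(b-2\varepsilon)_+$ and $a_-:=(\varepsilon p-b)_+$.
Adding labels for these two elements leads to objects $\Gamma_1=\Gamma\oplus\ZZ\epsilon_+\oplus\ZZ\epsilon_-$, $\Gamma_1^+$, $\mathcal{R}_1$ and $\Omega_1$, none of which depends on the values $g_\pm$.
Set $\omega:=[p]-\epsilon_+-\epsilon_-$.
We verify the assumptions of Proposition~\ref{prp:extend} for
\[
P:=\Gamma_1^++\NN\omega\andSep\Omega_2:=\{\lambda\in\Omega_1:\lambda(\omega)>0\}.
\]
Since $[a_+]+[a_-]\leq[p]$, we have $P\cap\Gamma\subseteq\Gamma^+$.

Every $\mu\in\mathcal{R}$ extends to an element of $\mathcal{R}_1$ that is nonnegative at $\omega$.
Since $A$ is RFD, the element $b$ has an eigenvalue in $(\varepsilon,2\varepsilon)$ in some finite-dimensional representation.
Thus, some $\mu_0\in\mathcal{R}$ has an extension that is strictly positive at $\omega$.
For $\lambda\in\Omega$ we have $\lambda-\delta\mu_0\in\Omega$ for small $\delta>0$.
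Hence $\lambda$ extends to a point of the convex set
\[
\{\lambda_1\in\operatorname{cone}(\mathcal{R}_1):\lambda_1(\omega)>0\}.
\]
This set has nonempty interior, because the values at $\epsilon_\pm$ may be slightly increased, and its interior is $\Omega_2$.
A linear surjection maps the interior of such a convex set onto the interior of its image.
So every $\lambda\in\Omega$, and in particular every $s\theta$, extends to an element of $\Omega_2$.

Let $\theta_1$ be given by Proposition~\ref{prp:extend}, and set $g_\pm:=\theta_1(\epsilon_\pm)$.
Then (A1) and (A2) hold.
Further, $\theta_1(\omega)\geq0$ and $s\theta_1(\omega)>0$ for every state $s$, so $g_++g_-<\kappa[p]$.
\end{proof}

\begin{lma}
\label{lma:adjoin}
Let $A$ be admissible, and let $t>0$.
Consider a datum as in Definition~\ref{dfn:datum}, and assume that:
\begin{itemize}
\item in case \textup{(I)}, $\kappa[p]=\kappa[q]$;
\item in case \textup{(II)}, $\chi(a)=0$ and there are bounds $(a,g)$ and $(c,h)$ with $g+h<\kappa[p]$.
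\end{itemize}
Then some admissible extension contains an element satisfying $R(t)$.
\end{lma}
\begin{proof}
Every bound determines an element of $\Gamma$, namely a basis vector or the class of a projection.
In case~(II), let $\omega\in\Gamma$ be $[p]$ minus the elements determined by the two given bounds, so that $\theta(\omega)>0$.
Let $\Omega_0$ be the set of $\lambda\in\Omega$ with $\lambda[p]=\lambda[q]$ and, in case~(II), $\lambda(\omega)>0$.
It contains every $s\theta$, and it is open in a rational subspace of $\Gamma^*$.
Hence it contains an integer-valued $\lambda$.

Let $\pi$ be a finite-dimensional representation, witnessing some $\mu\in\mathcal{R}$, and let $n\geq1$.
For large $r\in\NN$ we have $r\lambda-\mu\in\Omega$, so $m(r\lambda-\mu)\in\mathcal{R}$ for some $m\geq n$.
Then $mr\lambda$ is witnessed by a representation containing $\pi$, and this representation has room $n$.
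So the datum is solvable.
Let $A'$ be given by Theorem~\ref{thm:adjoin}.

Let $p',q'$ be projections over $A'$ and let $l\in\NN^I$ satisfy $[p']\leq[q']+\sum_i l_i[a_i]$ in $\Cu(A')$.
Let $x\in K_0(A)$ be any preimage of $[q']-[p']$.
We claim that
\begin{equation}
\label{eq:positive}
\theta(x,l)\geq0.
\end{equation}
Write $x=[q_0]-[p_0]$.
The projections $q'\oplus p_0$ and $p'\oplus q_0$ are stably equivalent over $A'$.
Adding $p_0$, a complement of $p'$ and an identity matrix to both sides, we get
\[
[p_0\oplus1_m]\leq[q_0\oplus1_m]+\sum_i l_i[a_i]\quad\text{in }\Cu(A')
\]
for some $m$.
Now apply Theorem~\ref{thm:adjoin}(2).
In case~(I), it shows that $(x,l)$ plus an integer multiple of $[p]-[q]$ lies in $\Gamma^+$.
In case~(II), it shows that $(x,l)-k\omega\in\Gamma^+$ for some $k\in\NN$.
In both cases, (A1) gives \eqref{eq:positive}.

Taking $p'=q'=0$ and $l=0$, we see that $\kappa$ is positive, and therefore zero, on the kernel of the surjection $K_0(A)\to K_0(A')$.
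So $\kappa$ descends to $K_0(A')$.
The representation $\chi$ has room $0$, so it extends to $A'$.
Keeping the labels, we obtain an extension, which satisfies (A1) by \eqref{eq:positive}.

Its group $\Gamma'$ is a quotient of $\Gamma$.
Thus $\Gamma'^*$ is a rational subspace of $\Gamma^*$, in which $\Omega_0\cap\Gamma'^*$ is open and contains every $s\theta$.
Each rational point of this open set has a multiple that is witnessed by a representation with room $0$, and that representation extends to $A'$.
An open set is contained in the convex hull of its rational points, so $\Omega_0\cap\Gamma'^*\subseteq\Omega'$.
This proves (A2).
\end{proof}

\begin{thm}
\label{thm:realization}
Let $G$ be a countable, atomless, simple Riesz group, and let $H\subseteq G$ be a subgroup.
Then $\Lambda(G,H)$ is isomorphic to the Cuntz semigroup of a separable, simple \ca{} of stable rank one.
\end{thm}
\begin{proof}
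Starting from $\CC$, we build a chain $A_1\subseteq A_2\subseteq\cdots$ of admissible extensions.
Let $e_n$ be the unit of $A_n$.
Along the way we choose increasing, countable, dense subsets $P_n\subseteq(A_n)_+$ that are closed under $b\mapsto(b-\varepsilon)_+$ for rational $\varepsilon>0$.
We perform the following tasks, where $\varepsilon$ and $t$ range over the positive rationals.
\begin{itemize}
\item[(T1)] Pass to $2\times2$ matrices infinitely often.
\item[(T2)] Apply Lemma~\ref{lma:summand} for every permitted triple $(\gamma,g',g)$.
\item[(T3)] Create a cut for $(e_n,b,\varepsilon)$, for all $n$ and all $b\in P_n$.
\item[(T4)] Solve $R(t)$ in case~(I), for $p=q=e_n$ and $f$ in a countable dense subset of $A_n$.
\item[(T5)] Make projections $p,q\in A_n$ with $\kappa[p]=\kappa[q]$ equivalent, using case~(I) with $f=0$.
\item[(T6)] Solve $R(t)$ in case~(II), for $p=e_n$ and any two bounds that come from cuts and satisfy the assumptions of Lemma~\ref{lma:adjoin}.
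\end{itemize}
Up to equivalence of projections, each stage creates countably many tasks, and a task can be performed at any later stage.
So a diagonal enumeration performs all of them.

Let $B$ be the inductive limit.
It carries a homomorphism $\kappa\colon K_0(B)\to\tilde H$ and a representation $\chi$.
Set $J:=\ker\chi$.
A projection $p\in B$ belongs to $J$ if and only if $\nu\kappa[p]=0$, that is, if and only if $\kappa[p]\in H$.

In (T4), the element $w$ is a unitary of $e_nBe_n$ with $\|f-w|f|_t\|\leq t$.
Hence $A_n$ lies in the closure of the invertible elements of $e_nBe_n$.
It follows that $B$ and $J$ have stable rank one.
We will show that $\Cu(J)\cong\Lambda(G,H)$.
Since $G$ is simple, this also proves that $J$ is simple.
We regard $\Cu(J)$ as an ideal of $\Cu(B)$.

\emph{Step 1: The map $\varphi$.}
Let $\mathcal{L}\subseteq\Cu(B)\times G$ be the submonoid generated by the pairs $([a],g)$, where $(a,g)$ is a bound at some stage.
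By (T1), every projection over $B$ is equivalent to one in some $A_n$.
If $p$ is a projection and $[p]\leq y$ with $(y,g)\in\mathcal{L}$, then this comparison holds at a finite stage, so $\kappa[p]\leq g$ by (A1).

For $x\in\Cu(B)$, let $\varphi(x)$ be the downward hereditary subset of $G$ generated by
\[
\big\{\kappa[p]-h:\ p\text{ a projection},\ (y,h)\in\mathcal{L},\ [p]\leq x+y\big\}.
\]
Then $0\in\varphi(x)$ and $\varphi(x)+\varphi(y)\subseteq\varphi(x+y)$.
The map $\varphi$ preserves order, and it sends suprema of increasing sequences to unions, since $[p]$ is compact.
By the previous paragraph,
\begin{equation}
\label{eq:upper}
x\leq y\text{ and }(y,g)\in\mathcal{L}\quad\Longrightarrow\quad\varphi(x)\subseteq\dn g.
\end{equation}
In particular, $\varphi([p])=\dn\kappa[p]$.

By (T1), the classes of elements of $\bigcup_nP_n$ are sup-dense in $\Cu(B)$.
Thus, given $x'\ll x$, for every large $n$ there is a cut $(a_\pm,g_\pm)$ for some $(e_n,b,\varepsilon)$ such that
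\begin{equation}
\label{eq:cut}
x'\leq[a_+]\leq[b]\leq x\andSep g_+\leq\kappa[e_n]-g_-\in\varphi(x).
\end{equation}
The last relation holds because $[e_n]\leq[b]+[a_-]$.
We obtain $\varphi(x')\subseteq\dn g_+\subseteq\varphi(x)$, so $\varphi(x)$ is an interval.
If also $y'\ll y$, with corresponding bound $(c_+,h_+)$, then $\varphi(x'+y')\subseteq\dn(g_++h_+)\subseteq\varphi(x)+\varphi(y)$ by \eqref{eq:upper}.
Hence $\varphi$ is additive.

Let $x\in\Cu(J)$, and assume that $\varphi(x)$ has a largest element $g$.
Choose $x'\ll x$ with $g\in\varphi(x')$, and a cut as in \eqref{eq:cut}.
Then $g\leq g_+\leq\kappa[e_n]-g_-\leq g$.
By Lemma~\ref{lma:cut}(2), $a_+$ is a projection with $\kappa[a_+]=g$.
It lies in $J$, so $g\in H$.
Thus $\varphi$ maps $\Cu(J)$ into $\Lambda(G,H)$.

\emph{Step 2: $\varphi$ is an order-embedding on $\Cu(J)$.}
Let $x,y\in\Cu(J)$ satisfy $\varphi(x)\subseteq\varphi(y)$, and let $x'\ll x$.
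Choose a cut as in \eqref{eq:cut}.
It suffices to show that $[a_+]\leq y$.
Choose $y'\ll y$ with $\kappa[e_n]-g_-\in\varphi(y')$.
Then choose $m\geq n$ and a cut $(c_\pm,h_\pm)$ for some $(e_m,b',\varepsilon')$ with $y'\leq[c_+]\leq[b']\leq y$.
By \eqref{eq:upper},
\[
g_+\leq\kappa[e_n]-g_-\leq h_+\leq\kappa[e_m]-h_-.
\]

If equality holds throughout, then $a_+$ and $c_+$ are projections with $\kappa[a_+]=\kappa[c_+]$.
By (T5), we have $[a_+]=[c_+]\leq y$.

Otherwise, $g_++h_-<\kappa[e_m]$.
Since $\chi(a_+)=0$, (T6) gives for each rational $t>0$ a unitary $w\in e_mBe_m$ such that $z:=w(a_+-t)_+w^*$ is orthogonal to $(c_--t)_+$.
For small $t$, there is $\delta>0$ with $b'+(c_--t)_+\geq\delta e_m$.
Then $zb'z\geq\delta z^2$, and so $(a_+-t)_+\precsim b'$.
Letting $t\to0$, we get $[a_+]\leq y$.

\emph{Step 3: $\varphi$ maps $\Cu(J)$ onto $\Lambda(G,H)$.}
Let $\gamma\in H$ with $\gamma>0$.
The unit of the summand added in (T2) for $(\gamma,0,\gamma)$ is a projection in $J$, and its class is mapped to $\dn\gamma$.

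An interval without a largest element is generated by a sequence $0<g_1<g_2<\cdots$.
For each $n$, choose $k\geq1$ with $ku>g_n$, and let $x_n$ be the class of $\iota$ in the summand added for $(ku,g_n,g_{n+1})$.
Then $x_n\in\Cu(J)$.
The two labels and the relation $[1]\leq[\iota]+[1-\iota]$ give $\dn g_n\subseteq\varphi(x_n)\subseteq\dn g_{n+1}$.
By Step~2, the sequence $(x_n)_n$ is increasing, and $\varphi(\sup_n x_n)$ is the given interval.
\end{proof}

\section{Divisibility, \texorpdfstring{$K_0$}{K0}-groups and the Jiang-Su algebra}
\label{sec:appl}

A \CuSgp{} is \emph{almost divisible} if, given $x'\ll x$ and $k\geq1$, there is $y$ with $ky\leq x$ and $x'\leq(k+1)y$.
Every countable subset of a simple, nonelementary \ca{} of stable rank one is contained in a separable subalgebra with the same three properties;
see \cite[II.8.5]{Bla06}.
In Corollaries~\ref{cor:divisible} and~\ref{cor:Z} we may therefore assume that $A$ is separable, and so that $\Cu(A)=\Lambda(G,H)$ by Corollary~\ref{cor:thin} and Theorem~\ref{thm:structure}.

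\begin{cor}
\label{cor:divisible}
Let $A$ be a simple, nonelementary \ca{} of stable rank one.
Then $\Cu(A)$ is almost divisible.
\end{cor}
\begin{proof}
Let $x'\ll x\neq0$ in $\Lambda(G,H)$, and let $k\geq1$.
There is $g\in x$ with $g>0$ and $x'\subseteq\dn g$.
Theorem~\ref{thm:farkas}, applied to $\{(g,-k),(-g,k+1)\}$, gives $m$ with $km<g<(k+1)m$.
Then $m>0$, and $y:=\{h\in G:h<m\}$ is an interval without a largest element.
We have $ky\subseteq x$.
Choosing $e>0$ with $(k+1)e<(k+1)m-g$, we see that $g\leq(k+1)(m-e)\in(k+1)y$.
\end{proof}

\begin{cor}
\label{cor:K0}
Let $(H,u)$ be a countable, simple ordered group with order unit.
Then $(H,u)\cong(K_0(A),[1])$ as ordered groups for a unital, separable, simple \ca{} $A$ of stable rank one.
If $H$ is a Riesz group, then $A$ can be chosen of real rank zero.
\end{cor}
\begin{proof}
By a theorem of Wehrung \cite{Weh98}, $H$ is an ordered subgroup of a simple Riesz group $G$.
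We may take $G$ countable, and atomless (replace $\ZZ$ by $\mathbb{Q}$ if necessary).
Realize $\Lambda(G,H)$ by Theorem~\ref{thm:realization}, and let $A$ be the corner of the stabilization given by a projection of class $\dn u$.
In stable rank one, the Murray-von Neumann semigroup is the monoid of compact elements \cite{CEI08}, which here is $H^+$.

If $H$ is an atomless Riesz group, take $G=H$.
Then every element of $\Cu(A)$ is the supremum of an increasing sequence of compact elements.
In stable rank one, this is equivalent to real rank zero \cite{CEI08}.
For $H=\ZZ$, take a matrix algebra.
\end{proof}

\begin{cor}
\label{cor:Z}
The Jiang-Su algebra $\mathcal{Z}$ embeds unitally into every unital, simple, infinite-dimensional \ca{} $A$ of stable rank one.
\end{cor}
\begin{proof}
Write $\Cu(A)=\Lambda(G,H)$, with $[1]=\dn u$.
As in the previous proof, there is a unital, simple, infinite-dimensional \ca{} $B$ of real rank zero with $\Cu(B)=\Lambda(G,G)$ and $[1]=\dn u$.
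By \cite{ER06}, $\mathcal{Z}$ embeds unitally into every unital \ca{} of real rank zero without finite-dimensional representations.
We obtain a \CuMor{} $\alpha$ from $\Cu(\mathcal{Z})=\NN\sqcup(0,\infty]$ to $\Lambda(G,G)$ with $\alpha(n)=\dn(nu)$ for $n\in\NN$.

Each $t\in(0,\infty]$ is the supremum of a sequence $(t_n)_n$ with $t_n+s_n=t_{n+1}$ for some $s_n\neq0$.
Since $\alpha(s_n)\neq0$, the interval $\alpha(t)$ has no largest element.
Thus $\alpha$ is a \CuMor{} into $\Lambda(G,H)=\Cu(A)$ that preserves the class of the unit.
Since $A$ has stable rank one, Robert's classification theorem \cite{Rob12} shows that every such morphism is induced by a unital $^*$-homomorphism $\mathcal{Z}\to A$.
\end{proof}

Our construction uses free extensions, and it gives no control over nuclearity or over $K_1$.

\begin{qst}
Is every $\Lambda(G,H)$ as in Theorem~\ref{thm:realization} the Cuntz semigroup of a separable, simple, nuclear \ca{} of stable rank one?
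\end{qst}

\begin{pbm}
Determine the range of the Cuntz semigroup on all separable \ca{s} of stable rank one.
In particular, does the property in Theorem~\ref{thm:thin} follow from the order-theoretic properties established in \cite{APRT22}?
\end{pbm}

\begin{thebibliography}{ABCPV26}

\bibitem[APRT22]{APRT22}
R.~Antoine, F.~Perera, L.~Robert, and H.~Thiel, \emph{$C^*$-algebras of stable rank one and their Cuntz semigroups}, Duke Math. J. \textbf{171} (2022).

\bibitem[APS11]{APS11}
R.~Antoine, F.~Perera, and L.~Santiago, \emph{Pullbacks, $C(X)$-algebras, and their Cuntz semigroup}, J. Funct. Anal. \textbf{260} (2011).

\bibitem[APT18]{APT18}
R.~Antoine, F.~Perera, and H.~Thiel, \emph{Tensor products and regularity properties of Cuntz semigroups}, Mem. Amer. Math. Soc. \textbf{251} (2018), no.~1199.

\bibitem[APT20a]{APT20a}
R.~Antoine, F.~Perera, and H.~Thiel, \emph{Abstract bivariant Cuntz semigroups}, Int. Math. Res. Not. IMRN (2020).

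\bibitem[APT20b]{APT20b}
R.~Antoine, F.~Perera, and H.~Thiel, \emph{Abstract bivariant Cuntz semigroups II}, Forum Math. \textbf{32} (2020).

\bibitem[ABCPV26]{ABCPV26}
P.~Ara, J.~Bosa, L.~Cantier, E.~Pardo, and E.~Vilalta, \emph{Super adaptable graphs and the realization problem}, preprint, arXiv:2609.21420.

\bibitem[Ber74]{Ber74}
G.~M. Bergman, \emph{Coproducts and some universal ring constructions}, Trans. Amer. Math. Soc. \textbf{200} (1974).

\bibitem[Bla06]{Bla06}
B.~Blackadar, \emph{Operator algebras}, Encyclopaedia Math. Sci., vol.~122, Springer, 2006.

\bibitem[BPT08]{BPT08}
N.~P. Brown, F.~Perera, and A.~S. Toms, \emph{The Cuntz semigroup, the Elliott conjecture, and dimension functions on $C^*$-algebras}, J. Reine Angew. Math. \textbf{621} (2008).

\bibitem[CEI08]{CEI08}
K.~T. Coward, G.~A. Elliott, and C.~Ivanescu, \emph{The Cuntz semigroup as an invariant for $C^*$-algebras}, J. Reine Angew. Math. \textbf{623} (2008).

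\bibitem[Cun78]{Cun78}
J.~Cuntz, \emph{Dimension functions on simple $C^*$-algebras}, Math. Ann. \textbf{233} (1978).

\bibitem[DHTW09]{DHTW09}
M.~Dadarlat, I.~Hirshberg, A.~S. Toms, and W.~Winter, \emph{The Jiang-Su algebra does not always embed}, Math. Res. Lett. \textbf{16} (2009).

\bibitem[EHS80]{EHS80}
E.~G. Effros, D.~E. Handelman, and C.-L. Shen, \emph{Dimension groups and their affine representations}, Amer. J. Math. \textbf{102} (1980).

\bibitem[ERS11]{ERS11}
G.~A. Elliott, L.~Robert, and L.~Santiago, \emph{The cone of lower semicontinuous traces on a $C^*$-algebra}, Amer. J. Math. \textbf{133} (2011).

\bibitem[ER06]{ER06}
G.~A. Elliott and M.~R{\o}rdam, \emph{Perturbation of Hausdorff moment sequences, and an application to $C^*$-algebras of real rank zero}, Operator Algebras: The Abel Symposium 2004, Springer, 2006.

\bibitem[EV00]{EV00}
G.~A. Elliott and J.~Villadsen, \emph{Perforated ordered $K_0$-groups}, Canad. J. Math. \textbf{52} (2000).

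\bibitem[EL92]{EL92}
R.~Exel and T.~A. Loring, \emph{Finite-dimensional representations of free product $C^*$-algebras}, Internat. J. Math. \textbf{3} (1992).

\bibitem[Fu25]{Fu25}
X.~Fu, \emph{From stable rank one to real rank zero: a note on tracial approximate oscillation zero}, preprint, 2025.

\bibitem[GP22]{GP22}
E.~Gardella and F.~Perera, \emph{The modern theory of Cuntz semigroups of $C^*$-algebras}, arXiv:2212.02290.

\bibitem[Goo86]{Goo86}
K.~R. Goodearl, \emph{Partially ordered abelian groups with interpolation}, Math. Surveys Monogr., vol.~20, Amer. Math. Soc., 1986.

\bibitem[HM04]{HM04}
J.~W. Helton and S.~A. McCullough, \emph{A Positivstellensatz for non-commutative polynomials}, Trans. Amer. Math. Soc. \textbf{356} (2004).

\bibitem[OPP05]{OPP05}
F.~Ortus, E.~Pardo, and F.~Perera, \emph{Simple Riesz groups having wild intervals}, arXiv:math/0405035.

\bibitem[Per97]{Per97}
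F.~Perera, \emph{The structure of positive elements for $C^*$-algebras with real rank zero}, Internat. J. Math. \textbf{8} (1997).

\bibitem[Rob12]{Rob12}
L.~Robert, \emph{Classification of inductive limits of 1-dimensional NCCW complexes}, Adv. Math. \textbf{231} (2012).

\bibitem[Rob13]{Rob13}
L.~Robert, \emph{The cone of functionals on the Cuntz semigroup}, Math. Scand. \textbf{113} (2013).

\bibitem[RR13]{RR13}
L.~Robert and M.~R{\o}rdam, \emph{Divisibility properties for $C^*$-algebras}, Proc. Lond. Math. Soc. (3) \textbf{106} (2013).

\bibitem[RW10]{RW10}
M.~R{\o}rdam and W.~Winter, \emph{The Jiang-Su algebra revisited}, J. Reine Angew. Math. \textbf{642} (2010).

\bibitem[Thi20]{Thi20}
H.~Thiel, \emph{Ranks of operators in simple $C^*$-algebras with stable rank one}, Comm. Math. Phys. \textbf{377} (2020).

\bibitem[TV22]{TV22}
H.~Thiel and E.~Vilalta, \emph{Covering dimension of Cuntz semigroups}, Adv. Math. \textbf{394} (2022).

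\bibitem[Tho03]{Tho03}
K.~Thomsen, \emph{On the $KK$-theory and the $E$-theory of amalgamated free products of $C^*$-algebras}, J. Funct. Anal. \textbf{201} (2003).

\bibitem[Tom05]{Tom05}
A.~S. Toms, \emph{Strong perforation in infinitely generated $K_0$-groups of simple $C^*$-algebras}, arXiv:math/0509425.

\bibitem[Tom08]{Tom08}
A.~S. Toms, \emph{On the classification problem for nuclear $C^*$-algebras}, Ann. of Math. (2) \textbf{167} (2008).

\bibitem[Vil22]{Vil22}
E.~Vilalta, \emph{The range problem and dimension theory for the Cuntz semigroup}, Ph.D. thesis, Universitat Aut\`onoma de Barcelona, 2022.

\bibitem[Weh98]{Weh98}
F.~Wehrung, \emph{Embedding simple commutative monoids into simple refinement monoids}, Semigroup Forum \textbf{56} (1998).

\end{thebibliography}

\end{document}
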